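\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Szeg\H{o}'s Theorem on the Ball and the Simplex]
{Szeg\H{o}'s Theorem for Orthogonal Polynomials on the Ball and the Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-degree asymptotics of the orthogonal polynomials of an
arbitrary measure on the ball, the simplex or the cube in $\mathbb{R}^d$, or on
a product of such domains. When the multi-index tends to infinity along an
interior ray, the rescaled norms of the monic polynomials converge to a
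geometric mean of the density that depends on the ray. The limit is positive
precisely under a directional Szeg\H{o} condition, and the orthonormal
polynomials are then asymptotic in $L^2$ to a sum of $2^d$ waves. No smoothness,
symmetry or factorization of the measure is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
The asymptotic theory of orthogonal polynomials on an interval is built around
Szeg\H{o}'s theorem \cite{Sze,Sim}. For a finite positive measure
$d\mu=\mu'dx+d\mu_s$ on $[-1,1]$, it states that the monic orthogonal
polynomials satisfy
\begin{equation}\label{classical}
\lim_{n\to\infty}4^n\int P_n^2\,d\mu=
\pi\exp\Bigl(\frac1\pi\int_{-1}^1\frac{\log\mu'(x)}{\sqrt{1-x^2}}\,dx\Bigr).
\end{equation}
When the right-hand side is positive, the orthonormal polynomials are moreover
asymptotic in the mean to a sum of two waves, with a phase determined by $\mu'$.

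In several variables the explicit theory of the classical weights on the ball
and the simplex is well developed \cite{DX}, but much less is known for general
measures. The $n$th root asymptotics of the norms is governed by Zaharjuta's
directional Chebyshev constants \cite{Zah,Blo}; see \cite{BBL} for the real
ball and simplex. Asymptotics of Christoffel functions, which involve sums over
all polynomials up to a given degree, was obtained in \cite{Xu1,KL}. Recently
Alpan, Bayraktar and Levenberg \cite{ABL} introduced multivariate Widom factors
in order to study the norms beyond the $n$th root scale, and extended the
one-dimensional lower bounds to products of planar sets. Strong asymptotics of
the individual polynomials is available for weights with special structure.
Ruijsenaars \cite{Rui} and van Diejen \cite{vD1,vD2} treat analytic Weyl group
invariant weights that factorize over a root system, and \cite{DGIX} contains
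explicit formulas for a class of Bernstein--Szeg\H{o} weights on the square.
When the variables separate, the problem on the ball reduces to one-dimensional
problems with varying weights, of the kind studied by Totik \cite{Tot} and by
Denisov and Yattselev \cite{DY}. To our knowledge, no analogue of
\eqref{classical} was known on the disc or the triangle, even for general smooth
positive weights.

The purpose of this paper is to prove Szeg\H{o}'s theorem on these domains, in
every dimension and for every measure. Let $P_\alpha$ be the monic orthogonal
polynomial with leading monomial $x^\alpha$. To each direction $\theta$ in the
open unit simplex we attach an explicit vector $c(\theta)$ and an explicit
probability measure $\nu_\theta$, and we show that
\begin{equation*}
\frac{1}{c(\theta)^{2\alpha+\one}}\int P_\alpha^2\,d\mu\longrightarrow
(2\pi)^d\exp\int\log\mu'\,d\nu_\theta
\qquad\text{when }\alpha=n\theta+o(\sqrt n),
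\end{equation*}
where $n=|\alpha|\to\infty$ and $\one=(1,\dots,1)$. If the limit is positive, we
also obtain the strong $L^2$-asymptotics of the orthonormal polynomials. On the
ball and the simplex, $\nu_\theta$ differs from the equilibrium measure as soon
as $d\ge2$. It lives on a proper subregion, and the Szeg\H{o} condition is
needed only there. The window $o(\sqrt n)$ cannot be enlarged to $O(\sqrt n)$
for general measures, but it can be removed when $\log\mu'\in L^p$ for some
$p>2$.

For the lower bound on the norms we pair the polynomials with a symmetrized wave
that is exactly orthogonal to all lower monomials. This device goes back to
Szeg\H{o} in one variable and was used for factorized weights in
\cite{Rui,vD1,vD2}. Our Propositions \ref{biorth} and \ref{reduction} follow the
pattern of Proposition 5.1 and Section 6.1 of \cite{vD2}. The factorization of
the weight is replaced here by the Helson--Lowdenslager theorem \cite{HL}, which
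we apply on a torus that depends on $\theta$ and is folded into the ball by a
triangular trigonometric polynomial map. For the upper bound we construct trial
polynomials that stay bounded at the folds and can be made small on the singular
part of $\mu$. Our results concern interior directions and convergence in the
mean; boundary directions, pointwise asymptotics and error bounds are not
addressed.

Section \ref{sec2} introduces the polynomials and the objects attached to a
direction. The asymptotic formulas are stated in Section \ref{sec3} for products
of balls, and Section \ref{sec4} specializes them to the cube, the disc and the
simplex. Sections \ref{sec5} and \ref{sec6} prepare the lower and the upper
bound, respectively, and Section \ref{sec7} completes the proofs.

\section{Multivariate Orthogonal Polynomials}\label{sec2}
\subsection{Domains and Monomials}
Fix a partition of $\{1,\dots,d\}$ into blocks of consecutive integers, and let
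\begin{equation*}
K=\Bigl\{x\in\mathbb{R}^d\Bigm|\sum_{j\in I}x_j^2\le1\text{ for every block }I\Bigr\}.
\end{equation*}
A single block gives the ball, and $d$ blocks give the cube. We write $k\lhd j$
if $k<j$ and both indices lie in the same block. For $v\in\mathbb{R}^d$ put
$v_j^+=\sum_{k\rhd j}v_k$, and let $\ell_j=\one_j^+$ be the number of indices
that follow $j$ in its block. Define
\begin{equation*}
r_j(x)=\Bigl(1-\sum_{k\lhd j}x_k^2\Bigr)^{1/2},\qquad y_j=x_j/r_j(x).
\end{equation*}
The coordinates $y$ identify the interior of $K$ with $(-1,1)^d$. One has
$r_j^2=\prod_{k\lhd j}(1-y_k^2)$ and $dx=\prod_jr_j\,dy$.

Let $\mathbb{N}=\{0,1,\dots\}$. We fix a translation invariant total order
$\prec$ on $\mathbb{Z}^d$ such that every element of $\mathbb{N}^d$ has finitely
many predecessors in $\mathbb{N}^d$, and such that the unit vectors satisfy
\begin{equation}\label{order}
0\prec e_j,\qquad e_k\prec e_j\quad\text{for }k\lhd j.
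\end{equation}
Every graded monomial order is of this type after a permutation of the variables
within the blocks. A polynomial has \emph{leading term} $\kappa x^\alpha$ if it
is of the form $\kappa x^\alpha+\sum_{\beta\prec\alpha}\kappa_\beta x^\beta$.

\subsection{Orthogonality}
Let $d\mu=\mu'dx+d\mu_s$ be the Lebesgue decomposition of a finite positive
Borel measure on $K$. For $\alpha\in\mathbb{N}^d$ we set
\begin{equation*}
\cN_\alpha(\mu)=\min\Bigl\{\int|P|^2d\mu\Bigm|P\text{ has leading term }x^\alpha\Bigr\}.
\end{equation*}
This is the squared norm of the monic orthogonal polynomial. If $\mu'$ does not
vanish almost everywhere, the Gram--Schmidt process yields real orthonormal
polynomials $p_\alpha$ with leading terms $\cN_\alpha(\mu)^{-1/2}x^\alpha$.

\subsection{Directional Measures}
Let $\Sigma=\{\theta\in(0,\infty)^d\mid\sum_j\theta_j=1\}$. For
$\theta\in\Sigma$ define
\begin{equation}\label{abc}
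b_j=\frac{\theta_j^+}{\theta_j+\theta_j^+},\qquad a_j=\sqrt{1-b_j^2},\qquad
c_j=\frac{a_j}2\prod_{k\lhd j}\frac{1+b_k}2 .
\end{equation}
Thus $0\le b_j<1$, and $b_j=0$ exactly when $\ell_j=0$. We write $c(\theta)$,
$b_j(\theta)$, etc., when the direction has to be displayed. Introduce the
polynomials
\begin{equation*}
q_j=a_j^2r_j^2-x_j^2,\qquad q_\theta=q_1\cdots q_d,
\end{equation*}
the region $Z_\theta=\{x\mid q_1(x)>0,\dots,q_d(x)>0\}\subset K$, and the
probability measure
\begin{equation}\label{nu}
d\nu_\theta=\frac{dx}{\pi^d\sqrt{q_\theta(x)}}
=\prod_{j=1}^d\frac{dy_j}{\pi\sqrt{a_j^2-y_j^2}}\qquad\text{on }Z_\theta .
\end{equation}
Its density with respect to $dx$ is denoted by $\nu_\theta'$. The asymptotics of
the norms will be expressed through
\begin{equation*}
\cG_\theta(\mu)=\exp\int\log\mu'\,d\nu_\theta,\qquad
A_{\alpha,\theta}(\mu)=(2\pi)^d\,c(\theta)^{2\alpha+\one}\,\cG_\theta(\mu).
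\end{equation*}
Since $\log\nu_\theta'\in L^1(\nu_\theta)$ and
$\mu'/\nu_\theta'\in L^1(\nu_\theta)$, the integral is well defined in
$[-\infty,\infty)$. We call $\cG_\theta(\mu)>0$ the \emph{Szeg\H{o} condition in
the direction $\theta$}.

\subsection{Szeg\H{o} Functions}
Let $\T^d=\mathbb{R}^d/(2\pi\mathbb{Z})^d$, with normalized Haar measure $dt$.
Let $\mathcal{H}^2$ consist of the $F\in L^2(\T^d)$ with $\widehat F(\gamma)=0$
for all $\gamma\succ0$, and let $\mathcal{P}$ be the set of trigonometric
polynomials $g=1+\sum_{\gamma\prec0}g_\gamma e^{i\gamma\cdot t}$. For
$0\le W\in L^1(\T^d)$ put $G(W)=\exp\int\log W\,dt$. We use the following
theorem of Helson and Lowdenslager \cite{HL}; see also \cite[Chapter 8]{Rud} and
\cite[Section 5]{Lyo}.

\emph{If $m$ is a finite positive measure on $\T^d$ with absolutely continuous
part $W\,dt$, then}
\begin{equation}\label{HL}
\inf_{g\in\mathcal{P}}\int|g|^2dm=G(W).
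\end{equation}
\emph{If $G(W)>0$, then there is a $D\in\mathcal{H}^2$ with $|D|^2=W$ and
$\widehat D(0)=G(W)^{1/2}$.}

This outer factor $D$ is unique (see Lemma \ref{stability}). To transfer $\mu$
to the torus, we define trigonometric polynomials $H_j$ and $X_j$ as follows.
Put $H_j=1$ if $j$ is the first index of its block, and
\begin{equation}\label{torus}
H_{j+1}=\frac{1+b_j}2H_j-\frac{1-b_j}2e^{-2it_j}\overline{H_j}\quad(j\lhd j+1),
\qquad X_j=a_j\operatorname{Re}\bigl(e^{it_j}H_j\bigr).
\end{equation}
Lemma \ref{angles} shows that $X_\theta=(X_1,\dots,X_d)$ maps $\T^d$ into $K$,
carries $dt$ to $\nu_\theta$, and is $2^d$-to-one over $Z_\theta$. Let
\begin{equation*}
W_\theta=(\mu'/\nu_\theta')\circ X_\theta\in L^1(\T^d).
\end{equation*}
If $\cG_\theta(\mu)>0$, then $G(W_\theta)>0$. We call the outer factor
$D_\theta$ of $W_\theta$ the \emph{Szeg\H{o} function}, and we put
$S_\theta=\overline{D_\theta}/|D_\theta|$.

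\section{Asymptotic Formulas}\label{sec3}
Throughout, $n=|\alpha|=\sum_j\alpha_j$, and $\mu$ is an arbitrary finite
positive measure on $K$. The first theorem extends \eqref{classical}.

\begin{theorem}[Norm Asymptotics]\label{thmA}
Let $\theta\in\Sigma$. If $n\to\infty$ and $\alpha=n\theta+o(\sqrt n)$, then
\begin{equation}\label{normasym}
\frac{\cN_\alpha(\mu)}{c(\theta)^{2\alpha+\one}}\longrightarrow(2\pi)^d\,\cG_\theta(\mu).
\end{equation}
Furthermore, $\cN_\alpha(\mu)\ge2^{-d}A_{\alpha,\theta}(\mu)$ for all
$\alpha\in\mathbb{N}^d$.
\end{theorem}

The Szeg\H{o} condition in the direction $\theta$ is therefore necessary and
sufficient for the limit to be positive. The limit does not depend on $\mu_s$,
on the restriction of $\mu$ to $K\setminus Z_\theta$, or on the choice of the
order subject to \eqref{order}.

When $\cG_\theta(\mu)>0$, we define the asymptotic function
\begin{equation}\label{Psi}
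\Psi_{\alpha,\theta}(x)=\sqrt{2^{-d}\nu_\theta'(x)}
\sum_{t:\,X_\theta(t)=x}S_\theta(t)\,e^{i\alpha\cdot t}\qquad(x\in Z_\theta),
\end{equation}
and we set $\Psi_{\alpha,\theta}=0$ outside $Z_\theta$.

\begin{theorem}[Strong Asymptotics]\label{thmB}
Let $\theta\in\Sigma$ with $\cG_\theta(\mu)>0$. If $n\to\infty$ and
$\alpha=n\theta+o(\sqrt n)$, then
\begin{equation}\label{strong}
\int_K\bigl|p_\alpha\sqrt{\mu'}-\Psi_{\alpha,\theta}\bigr|^2dx
+\int_Kp_\alpha^2\,d\mu_s\longrightarrow0 .
\end{equation}
Moreover, for all $F\in C(K)$ and $\gamma,\gamma'\in\mathbb{Z}^d$,
\begin{equation}\label{matrix}
\int_KF\,p_{\alpha+\gamma}\,p_{\alpha+\gamma'}\,d\mu\longrightarrow
\int_{\T^d}F(X_\theta(t))\,e^{i(\gamma-\gamma')\cdot t}\,dt .
\end{equation}
\end{theorem}

In particular, $p_\alpha^2\,d\mu$ converges weakly to $\nu_\theta$, and the
recurrence coefficients for multiplication by $x_j$ converge to the Fourier
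coefficients of $X_j$.

Both theorems allow the direction to move, provided that the geometric mean
varies continuously. A sequence of pairs
$(\alpha,\eta)\in\mathbb{N}^d\times\Sigma$ is called \emph{admissible with limit
$\theta\in\Sigma$} if
\begin{equation*}
n\to\infty,\qquad\eta\to\theta,\qquad\alpha=n\eta+o(\sqrt n).
\end{equation*}
We suppress the index of the sequence. Note that $(\alpha+\gamma,\eta)$ is then
also admissible for each fixed $\gamma\in\mathbb{Z}^d$, once finitely many terms
are discarded.

\begin{theorem}[Varying Directions]\label{thmC}
Let $(\alpha,\eta)$ be admissible with limit $\theta$, and assume that
$\cG_\eta(\mu)\to\cG_\theta(\mu)$. Then \eqref{normasym} holds with $c(\eta)$ in
place of $c(\theta)$. If $\cG_\theta(\mu)>0$, then \eqref{strong} holds with
$\Psi_{\alpha,\eta}$ in place of $\Psi_{\alpha,\theta}$, and \eqref{matrix}
holds unchanged.
\end{theorem}

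\begin{corollary}[Uniform Asymptotics]\label{corU}
If $\log\mu'\in L^p(K,dx)$ for some $p>2$, then
$\cN_\alpha(\mu)/A_{\alpha,\alpha/n}(\mu)\to1$, and \eqref{strong} holds with
$\Psi_{\alpha,\alpha/n}$, as $n\to\infty$ with $\alpha/n$ in any compact subset
of $\Sigma$.
\end{corollary}

The directional conditions are tied to a global one through the Chebyshev weight
\begin{equation}\label{sigma}
d\sigma=\prod_I\Bigl(1-\sum_{j\in I}x_j^2\Bigr)^{-1/2}dx
=\prod_{j=1}^d(1-y_j^2)^{(\ell_j-1)/2}dy_j .
\end{equation}
On the ball and the cube, $\omega=\sigma/\sigma(K)$ is the pluripotential
equilibrium measure, which is the measure used in the Szeg\H{o} condition of
\cite{ABL}.

\begin{corollary}[Global Szeg\H{o} Condition]\label{corG}
Let $d\theta$ be the uniform probability measure on $\Sigma$. Then
\begin{equation*}
\int_\Sigma\log\cG_\theta(\mu)\,d\theta=\int_K\log\mu'\,d\omega .
\end{equation*}
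If the right-hand side is finite, then Theorem \ref{thmB} applies in almost
every direction.
\end{corollary}

\section{Specialization to the Classical Domains}\label{sec4}
\subsection{The Cube}
Here $X_j=\cos t_j$ and $c_j=1/2$, and $\nu_\theta$ is the product of the
arcsine measures for every $\theta$. Theorem \ref{thmC} with $\eta=\alpha/n$
shows that, for every measure $\mu$,
\begin{equation*}
4^n\cN_\alpha(\mu)\longrightarrow\pi^d\exp\int_{[-1,1]^d}\log\mu'(x)
\prod_{j=1}^d\frac{dx_j}{\pi\sqrt{1-x_j^2}}
\end{equation*}
as $n\to\infty$ with $\alpha/n$ in a compact subset of $\Sigma$. For $d=1$ this
is \eqref{classical}.

\subsection{The Disc}
For $\theta=(1-b,b)$ and $a=\sqrt{1-b^2}$, the region $Z_\theta$ is the part of
the open disc where $|x_1|<a$, and
\begin{equation*}
c=\Bigl(\frac a2,\frac{1+b}4\Bigr),\qquad
X_\theta(t)=\Bigl(a\cos t_1,\ \frac{1+b}2\cos t_2-\frac{1-b}2\cos(t_2-2t_1)\Bigr).
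\end{equation*}
The number $c^{\theta}$ agrees with the directional Chebyshev constant computed
in \cite{BBL}.

The disc also shows that the window in Theorem \ref{thmA} is sharp. Take
$\theta=(\frac12,\frac12)$ and $\alpha=(k+m,k)$ with
$m=\lfloor s\sqrt k\rfloor$, where $s>0$ is fixed and $k\to\infty$. The function
$\alpha_1\log(1-b^2)+2\alpha_2\log(1+b)$ is maximal at $b=\alpha_2/n$, and its
second derivative there is asymptotic to $-16k/3$. Since
$\frac12-\alpha_2/n\sim m/(4k)$, Corollary \ref{corU} gives
\begin{equation*}
\cN_\alpha(dx)\sim(2\pi)^2e^{s^2/6}c(\theta)^{2\alpha+\one}.
\end{equation*}
So \eqref{normasym} fails in a window of size $O(\sqrt n)$. No change of
normalization repairs this. Indeed, let $\mu$ be the restriction of $dx$ to
$Z_\theta$. Multiplication by the monic Chebyshev polynomial of $[-a,a]$ of
degree $m$ in $x_1$ shows that
$\cN_\alpha(\mu)\le4c_1^{2m}\cN_{(k,k)}(\mu)$. Theorem \ref{thmA} then yields
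$\limsup\cN_\alpha(\mu)/\cN_\alpha(dx)\le4e^{-s^2/6}$, which is less than $1$
for large $s$, although $\cG_\theta(\mu)=\cG_\theta(dx)$.

\subsection{The Simplex}
We use the familiar quadratic correspondence between the ball and the simplex
\cite{Xu2}. Choose $s_j\in\{1,2\}$, constant on each block, and let
$\Pi(x)=(x_1^{s_1},\dots,x_d^{s_d})$. Then $\widetilde K=\Pi(K)$ is an arbitrary
product of balls and standard simplices. Put
$\tilde\nu_\theta=\Pi_*\nu_\theta$ and $\tilde c_j=c_j^{s_j}$. For a single
simplex, with coordinates $u$ and $R_j=1-u_1-\dots-u_{j-1}$, this gives
\begin{equation*}
d\tilde\nu_\theta=\prod_{j=1}^d\frac{du_j}{\pi\sqrt{u_j(a_j^2R_j-u_j)}}
\qquad\text{on }\{u\mid0<u_j<a_j^2R_j\text{ for all }j\}.
\end{equation*}

\begin{corollary}[Szeg\H{o}'s Theorem on Simplices]\label{corS}
Let $\tilde\mu$ be a finite positive measure on $\widetilde K$, and let
$\theta\in\Sigma$. If $n\to\infty$ and $\alpha=n\theta+o(\sqrt n)$, then
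\begin{equation*}
\frac{\cN_\alpha(\tilde\mu)}{\tilde c(\theta)^{2\alpha+\one}}\longrightarrow
(2\pi)^d\exp\int\log\tilde\mu'\,d\tilde\nu_\theta .
\end{equation*}
\end{corollary}

\begin{proof}
Let $\mu$ be the measure on $K$ that satisfies $\Pi_*\mu=\tilde\mu$ and is
invariant under the sign changes of the $x_j$ with $s_j=2$. Its density is
$\mu'=(\tilde\mu'\circ\Pi)\prod_{s_j=2}|x_j|$. Order the exponents $\beta$ of
the monomials in $x$ by comparing the vectors $(2\beta_j/s_j)_j$ in the order
$\prec$. This order satisfies the assumptions of Section \ref{sec2}. Averaging
over the sign changes deletes the monomials that are not functions of $\Pi(x)$,
and it does not increase the norm in $L^2(\mu)$. Hence
$\cN_\alpha(\tilde\mu)=\cN_{s\alpha}(\mu)$, where $s\alpha=(s_j\alpha_j)_j$. The
direction $s\theta/|s\theta|$ has the same parameters \eqref{abc} as $\theta$.
It remains to apply Theorem \ref{thmA} and the identity
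$\int\log|x_j|\,d\nu_\theta=\log c_j$ from \eqref{means} below.
\end{proof}

When the limit is positive, the same argument shows that the orthonormal
polynomials of $\tilde\mu$ satisfy $\tilde p_\alpha\circ\Pi=p_{s\alpha}$. Their
strong asymptotics is thus given by Theorem \ref{thmB}.

\section{The Asymptotic Functions}\label{sec5}
We first describe the map $X_\theta$. Put
\begin{equation*}
h_j(\varphi)=\frac{1+b_j}2-\frac{1-b_j}2e^{-2i\varphi}
=e^{-i\varphi}(b_j\cos\varphi+i\sin\varphi),
\end{equation*}
so that $|h_j|^2=1-a_j^2\cos^2\varphi$. If $\ell_j>0$, then $h_j$ has positive
real part. In that case $\psi_j=\arg h_j\in(-\frac\pi2,\frac\pi2)$ is smooth,
odd and periodic, and $\psi_j'=b_j|h_j|^{-2}-1$. If $\ell_j=0$, we put
$\psi_j=0$. The triangular map $t=\tau_\theta(\varphi)$ given by
\begin{equation*}
t_j=\varphi_j-\sum_{k\lhd j}\psi_k(\varphi_k)
\end{equation*}
is a measure preserving diffeomorphism of $\T^d$. The sign changes
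$\varepsilon\in\{\pm1\}^d$ act on $\varphi$ coordinatewise.

\begin{lemma}\label{angles}
At $t=\tau_\theta(\varphi)$, the point $x=X_\theta(t)$ lies in $K$ and satisfies
\begin{equation*}
r_j(x)=\prod_{k\lhd j}|h_k(\varphi_k)|>0,\qquad y_j=a_j\cos\varphi_j .
\end{equation*}
Consequently $X_\theta$ carries $dt$ to $\nu_\theta$. Its nonempty fibres are
the sets $\{\tau_\theta(\varepsilon\varphi)\}_\varepsilon$, and these have $2^d$
elements over $Z_\theta$. Furthermore,
\begin{equation}\label{means}
\int\log\sqrt{q_j}\,d\nu_\theta=\int\log|x_j|\,d\nu_\theta=\log c_j,\qquad
\int\log\sqrt{1-y_j^2}\,d\nu_\theta=\log\frac{1+b_j}2 .
\end{equation}
\end{lemma}

\begin{proof}
Assume inductively that $H_j=\prod_{k\lhd j}h_k(\varphi_k)$ and $|H_j|=r_j(x)$.
Then $e^{it_j}H_j=|H_j|e^{i\varphi_j}$. This gives $x_j=a_jr_j\cos\varphi_j$ and
$e^{-2it_j}\overline{H_j}=e^{-2i\varphi_j}H_j$. If $j\lhd j+1$, it follows that
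$H_{j+1}=H_jh_j(\varphi_j)$ and $|H_{j+1}|^2=r_j^2-x_j^2=r_{j+1}^2$, which
completes the induction. The claims about $\nu_\theta$ and the fibres follow
from $y_j=a_j\cos\varphi_j$ and \eqref{nu}. Finally,
$\sqrt{q_j}=a_jr_j|\sin\varphi_j|$. The mean value of $\log|h_j|$ is
$\log\frac{1+b_j}2$, and that of $\log|\sin|$ and of $\log|\cos|$ is $-\log2$.
This proves \eqref{means}.
\end{proof}

By \eqref{nu} and \eqref{means},
\begin{equation}\label{GW}
G(W_\theta)=\pi^dc^{\one}\cG_\theta(\mu),\qquad
A_{\alpha,\theta}(\mu)=2^dc^{2\alpha}G(W_\theta).
\end{equation}
The next lemma is the property of the torus on which the lower bound rests.

\begin{lemma}\label{leading}
If $P$ has leading term $\kappa x^\alpha$, then
$P(X_\theta(t))=\kappa c^\alpha e^{i\alpha\cdot t}$ plus a linear combination of
the $e^{i\gamma\cdot t}$ with $\gamma\prec\alpha$.
\end{lemma}

\begin{proof}
We claim that all frequencies $\gamma$ of $H_j$ satisfy
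$-2e_j\prec\gamma\preceq0$, and that the constant term of $H_j$ is
$\prod_{k\lhd j}\frac{1+b_k}2$. This is clear for the first index of a block. If
it holds for $j$, then the frequencies $-2e_j-\gamma$ of
$e^{-2it_j}\overline{H_j}$ satisfy $-2e_j\preceq-2e_j-\gamma\prec0$. Since
$-2e_{j+1}\prec-2e_j$, the claim follows for $j+1$ from \eqref{torus}.

Now $X_j=\frac{a_j}2(e^{it_j}H_j+e^{-it_j}\overline{H_j})$, and the frequencies
$-e_j-\gamma$ of the second summand precede $e_j$. Hence $X_j$ equals
$c_je^{it_j}$ plus lower frequencies. Taking products proves the lemma.
\end{proof}

\begin{proposition}[Partial Biorthogonality]\label{biorth}
Let $\cG_\theta(\mu)>0$, and let $P$ have leading term $\kappa x^\alpha$. Then
\begin{equation*}
\int_KP\sqrt{\mu'}\;\overline{\Psi_{\alpha,\theta}}\,dx
=\kappa A_{\alpha,\theta}(\mu)^{1/2},\qquad
\int_K|P|^2d\mu\ge2^{-d}|\kappa|^2A_{\alpha,\theta}(\mu).
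\end{equation*}
\end{proposition}

\begin{proof}
By Lemma \ref{leading}, the function
$F=(P\circ X_\theta)e^{-i\alpha\cdot t}D_\theta$ lies in $\mathcal{H}^2$ and has
mean value $\kappa c^\alpha G(W_\theta)^{1/2}$. We lift the first integral to
the torus and use $\sqrt{W_\theta}\,\overline{S_\theta}=D_\theta$. The $2^d$
terms of \eqref{Psi} contribute equally, because the sign changes preserve the
measure. The integral therefore equals $2^{d/2}\int F\,dt$. Also
$\int|P|^2d\mu\ge\int|F|^2dt\ge|\int F\,dt|^2$. Both claims now follow from
\eqref{GW}.
\end{proof}

\begin{lemma}\label{stability}
If $G(W)>0$, then the outer factor $D$ is the only $F\in\mathcal{H}^2$ with
$|F|^2\le W$ and $\widehat F(0)=G(W)^{1/2}$. If $\eta\to\theta$ and
$\cG_\eta(\mu)\to\cG_\theta(\mu)>0$, then $S_\eta\to S_\theta$ in $L^2(\T^d)$.
\end{lemma}

\begin{proof}
For $f\in\mathcal{H}^2$ and $g\in\mathcal{P}$ one has
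$\widehat f(0)=\int fg\,dt$. So \eqref{HL} gives
$|\widehat f(0)|^2\le G(|f|^2)$. For $f=(F+D)/2$ we obtain
$G(W)\le G(|f|^2)$, while $|f|^2\le W$. Hence $|f|^2=W$ almost everywhere, and
$F=D$ by the strict convexity of the disc.

The linear map $\mu'\mapsto W_\eta=(\pi^d\mu'\sqrt{q_\eta})\circ X_\eta$ is a
contraction from $L^1(K)$ to $L^1(\T^d)$. For continuous $\mu'$ the image
depends continuously on $\eta$, and by density the same is true for all $\mu'$.
Thus $|D_\eta|\to|D_\theta|$ in $L^2$. Every weak limit point $F$ of $D_\eta$
lies in $\mathcal{H}^2$ and satisfies $|F|\le|D_\theta|$. By \eqref{GW} it also
satisfies $\widehat F(0)=G(W_\theta)^{1/2}$, so $F=D_\theta$. Since the norms
converge as well, $D_\eta\to D_\theta$ in $L^2$. As $D_\theta\ne0$ almost
everywhere, the unimodular functions $S_\eta$ converge to $S_\theta$ in measure,
and hence in $L^2$.
\end{proof}

\begin{proposition}[Inner Products]\label{inner}
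Let $(\alpha,\eta)$ be admissible with limit $\theta$, and let
$\cG_\eta(\mu)\to\cG_\theta(\mu)>0$. For $F\in C(K)$ and
$\gamma,\gamma'\in\mathbb{Z}^d$,
\begin{equation*}
\int_KF\,\Psi_{\alpha+\gamma,\eta}\overline{\Psi_{\alpha+\gamma',\eta}}\,dx
\longrightarrow\int_{\T^d}F(X_\theta(t))\,e^{i(\gamma-\gamma')\cdot t}dt .
\end{equation*}
\end{proposition}

\begin{proof}
One has $\alpha\cdot\tau_\eta(\varphi)=\sum_j\Theta_j(\varphi_j)$, with the odd
functions $\Theta_j(\varphi)=\alpha_j\varphi-\alpha_j^+\psi_j(\varphi)$. By
Lemma \ref{angles}, the left-hand side therefore equals
\begin{equation*}
2^{-d}\sum_{\varepsilon,\varepsilon'}\int_{\T^d}f_{\varepsilon,\varepsilon'}(\varphi)
\exp\Bigl(i\sum_j(\varepsilon_j-\varepsilon_j')\Theta_j(\varphi_j)\Bigr)d\varphi .
\end{equation*}
Here
\begin{equation*}
f_{\varepsilon,\varepsilon'}(\varphi)=F(X_\eta(t))\,S_\eta(t)\overline{S_\eta(t')}\,
e^{i\gamma\cdot t-i\gamma'\cdot t'},\qquad
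t=\tau_\eta(\varepsilon\varphi),\quad t'=\tau_\eta(\varepsilon'\varphi).
\end{equation*}
Each of the $2^d$ integrals with $\varepsilon=\varepsilon'$ equals
$\int F(X_\eta(t))e^{i(\gamma-\gamma')\cdot t}dt$, which has the stated limit.

Suppose that $\varepsilon_j\ne\varepsilon_j'$ for some $j$. The maps $\tau_\eta$
preserve the measure and converge uniformly to $\tau_\theta$. So Lemma
\ref{stability} implies that $f_{\varepsilon,\varepsilon'}$ converges in $L^1$.
Up to an arbitrarily small error, we may thus replace it by a fixed smooth
function whose support avoids $\{\sin\varphi_j=0\}$. On that support
$\Theta_j''=O(n)$, and
\begin{equation*}
\frac{\Theta_j'(\varphi_j)}n\longrightarrow
(\theta_j+\theta_j^+)\frac{a_j^2\sin^2\varphi_j}{1-a_j^2\cos^2\varphi_j}>0
\end{equation*}
uniformly. An integration by parts in $\varphi_j$ shows that the resulting
integral is $O(1/n)$.
\end{proof}

\begin{proposition}[Reduction to the Norms]\label{reduction}
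Under the assumptions of Proposition \ref{inner},
\begin{equation*}
\liminf\cN_\alpha(\mu)/A_{\alpha,\eta}(\mu)\ge1 .
\end{equation*}
If $\cN_{\alpha+\gamma}(\mu)/A_{\alpha+\gamma,\eta}(\mu)\to1$ for every
$\gamma\in\mathbb{Z}^d$, then \eqref{strong} holds with $\Psi_{\alpha,\eta}$,
and \eqref{matrix} holds.
\end{proposition}

\begin{proof}
Proposition \ref{inner} gives $\int|\Psi_{\alpha,\eta}|^2dx\to1$. Expanding the
square and applying Proposition \ref{biorth} to $p_\alpha$, we find
\begin{equation*}
\int_K\bigl|p_\alpha\sqrt{\mu'}-\Psi_{\alpha,\eta}\bigr|^2dx+\int_Kp_\alpha^2d\mu_s
=2-2\Bigl(\frac{A_{\alpha,\eta}(\mu)}{\cN_\alpha(\mu)}\Bigr)^{1/2}+o(1).
\end{equation*}
The left-hand side is nonnegative, which proves the first claim. Under the
additional hypothesis it tends to zero, and the same holds with $\alpha+\gamma$
in place of $\alpha$. Then \eqref{matrix} follows from Proposition \ref{inner}
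and the Cauchy--Schwarz inequality.
\end{proof}

\section{The Trial Polynomials}\label{sec6}
The trial polynomials are built from the classical orthonormal basis for the
weight $\sigma$ in \eqref{sigma}, cf.\ \cite{DX}. Let $C_m^\lambda$ be the
Gegenbauer polynomial of degree $m$, normalized to have positive leading
coefficient and to be orthonormal with respect to $(1-y^2)^{\lambda-1/2}dy$. For
$\alpha\in\mathbb{N}^d$ put $\lambda_j=\alpha_j^++\ell_j/2$ and
\begin{equation}\label{Y}
Y_\alpha=\prod_{j=1}^dr_j^{\alpha_j}C_{\alpha_j}^{\lambda_j}(x_j/r_j)
=\prod_{j=1}^d(1-y_j^2)^{\alpha_j^+/2}C_{\alpha_j}^{\lambda_j}(y_j).
\end{equation}

\begin{proposition}[Triangularity]\label{triang}
The $Y_\alpha$ are the orthonormal polynomials $p_\alpha$ of $\sigma$ for the
order $\prec$. Moreover, $\int x_jY_\alpha Y_{\alpha+\gamma}\,d\sigma=0$ unless
$|\gamma_k|\le2$ for all $k$.
\end{proposition}

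\begin{proof}
The second expression in \eqref{Y} shows that $\int Y_\alpha^2d\sigma=1$. If
$\alpha\ne\beta$ and $j$ is the largest index with $\alpha_j\ne\beta_j$, then
$\alpha_j^+=\beta_j^+$, and the integral over $y_j$ in
$\int Y_\alpha Y_\beta\,d\sigma$ vanishes.

Write $\beta\sqsubseteq\alpha$ if $\beta_k+\beta_k^+\le\alpha_k+\alpha_k^+$ for
all $k$. In that case $\alpha-\beta$ is a nonnegative integer combination of
vectors $e_k$ and of vectors $e_k-e_{k-1}$ with $k-1\lhd k$. Hence
$\beta\preceq\alpha$. By parity, $r_j^mC_m^\lambda(x_j/r_j)$ is a combination of
the polynomials $x_j^{m-2l}r_j^{2l}$. So $Y_\alpha$ involves only monomials
$x^\beta$ with $\beta\sqsubseteq\alpha$, and the coefficient of $x^\alpha$ is
the product of the leading coefficients of the $C_{\alpha_j}^{\lambda_j}$. This
proves the first claim.

It also follows that $x_jY_\alpha$ lies in the span of the $Y_\beta$ with
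$\beta\sqsubseteq\alpha+e_j$. By symmetry, a nonzero integral requires both
$\gamma\sqsubseteq e_j$ and $-\gamma\sqsubseteq e_j$. Then
$|\gamma_k+\gamma_k^+|\le1$ for all $k$, whence $|\gamma_k|\le2$.
\end{proof}

In the rest of this section, $(\alpha,\eta)$ is admissible with limit $\theta$.

\begin{proposition}[The Chebyshev Weight]\label{cheb}
One has $\cG_\eta(\sigma)\to\cG_\theta(\sigma)>0$ and
$\cN_\alpha(\sigma)/A_{\alpha,\eta}(\sigma)\to1$. Consequently \eqref{matrix}
holds for $\mu=\sigma$.
\end{proposition}

\begin{proof}
Since $\sigma'=\prod_j(1-y_j^2)^{-1/2}$, Eq.~\eqref{means} gives
$\cG_\eta(\sigma)=\prod_j2/(1+b_j(\eta))$. This proves the first claim. Next,
$\cN_\alpha(\sigma)=\prod_j\rho(\alpha_j,\lambda_j)$, where
\begin{equation*}
\rho(m,\lambda)=\frac{2\pi\,m!\,\Gamma(m+2\lambda)}
{4^{m+\lambda}\,\Gamma(m+\lambda)\Gamma(m+\lambda+1)}
\end{equation*}
is the squared norm of the monic Gegenbauer polynomial \cite[Section 4.7]{Sze}.
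As $m\to\infty$, Stirling's formula yields, uniformly in $\lambda\ge0$,
\begin{equation}\label{stirling}
\rho(m,\lambda)\sim2\pi\Bigl(\frac{\sqrt{1-b^2}}2\Bigr)^{2m+1}
\Bigl(\frac{1+b}2\Bigr)^{2\lambda-1},\qquad b=\frac\lambda{m+\lambda}.
\end{equation}
Take $m=\alpha_j$ and $\lambda=\lambda_j$. The function
$b\mapsto m\log(1-b^2)+2\lambda\log(1+b)$ has a critical point at
$b=\lambda/(m+\lambda)$, and its second derivative is $O(n)$ near that point. By
admissibility, $\lambda/(m+\lambda)=b_j(\eta)+o(n^{-1/2})$. Hence
\eqref{stirling} remains valid with $b=b_j(\eta)$. Since
$2\lambda_j=(2\alpha+\one)_j^+$, the product over $j$ of these expressions is
$A_{\alpha,\eta}(\sigma)$. The same applies to $\alpha+\gamma$, so Proposition
\ref{reduction} gives \eqref{matrix}.
\end{proof}

The $Y_\alpha$ can become large near the boundary of $Z_\eta$. Multiplication by
$q_\eta$ compensates for this growth, as we now show by an energy argument of
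Sonin type (cf.\ \cite[Chapter VII]{Sze}).

\begin{proposition}[Uniform Bound]\label{bound}
There is a constant $B_\theta$, depending only on $\theta$, such that
$\limsup\max_K|q_\eta Y_\alpha|\le B_\theta$.
\end{proposition}

\begin{proof}
Let $a=a_j(\eta)$, $b=b_j(\eta)$, $\ell=\ell_j$ and $\lambda=\lambda_j$. Since
$|q_j|\le|a^2-y_j^2|$, it suffices to bound $(a^2-y^2)f$ on $[-1,1]$, where
$f=(1-y^2)^{\alpha_j^+/2}C_{\alpha_j}^\lambda(y)$. If $\ell=0$, then $f$ is a
normalized Chebyshev polynomial and $|f|\le1$.

Let $\ell>0$, so that $b_j(\theta)>0$ and $\lambda\to\infty$. Put $y=\cos\xi$
and $u(\xi)=(\sin\xi)^\lambda C_{\alpha_j}^\lambda(\cos\xi)$. Then
$f=u/(\sin\xi)^{\ell/2}$ and $\int_0^\pi u^2d\xi=1$. By
\cite[Section 4.7]{Sze},
\begin{equation*}
u''+\Phi u=0,\qquad\Phi=N^2-\frac{M^2}{\sin^2\xi},\qquad
N=\alpha_j+\lambda,\quad M=\sqrt{\lambda(\lambda-1)} .
\end{equation*}
Integration by parts gives $\int_0^\pi u'^2=\int_0^\pi\Phi u^2\le N^2$. In
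particular,
\begin{equation}\label{crude}
u^2\le2N .
\end{equation}

By symmetry we may restrict to $0<\xi\le\pi/2$. There the energy
$E=u'^2+\Phi u^2$ satisfies $E(0+)=0$ and $E'=\Phi'u^2\ge0$. From
$\int_0^{\pi/2}E\le N^2$ we get $E(\pi/4)\le4N^2/\pi$. On $[\pi/4,\pi/2]$ one
has $\Phi'\le4M^2$, so $E$ increases there by at most $2M^2$. Hence
$0\le E\le4N^2$ throughout.

Let $\hat b=M/N=\sin\xi_0$ with $0<\xi_0<\pi/2$. For $\xi\ge\xi_0$ we have
$0\le\Phi u^2\le E\le4N^2$. For $\xi<\xi_0$ we have $u''=|\Phi|u$, so $u$ and
$u'$ are positive and increasing. Since $E\ge0$, it follows that
\begin{equation}\label{forbidden}
|\Phi|u^2\le u'^2\le u'(\xi_0)^2=E(\xi_0)\le4N^2\qquad(\xi<\xi_0).
\end{equation}
In both ranges, therefore,
\begin{equation}\label{bernstein}
|\sin^2\xi-\hat b^2|\,u^2\le4\sin^2\xi .
\end{equation}
Now $a^2-y^2=\sin^2\xi-b^2$, and $\hat b=b+o(n^{-1/2})$ by admissibility. So
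\eqref{crude} and \eqref{bernstein} give $|(a^2-y^2)u|\le2+o(1)$ uniformly.
Where $\sin\xi\ge\hat b/2$, we conclude that
$|(a^2-y^2)f|\le(2+o(1))(2/\hat b)^{\ell/2}$.

Where $\sin\xi\le\hat b/2$, the first inequality in \eqref{forbidden} gives
$u'/u\ge M/(2\sin\xi)$. For large $n$ this exceeds $\frac\ell2\cot\xi$, so $f$
is positive and increasing in $\xi$. At the endpoint $\sin\xi=\hat b/2$ one has
$u^2\le4/3$ by \eqref{bernstein}. The same bound on $(a^2-y^2)f$ thus holds in
this range too. Since $\hat b\to b_j(\theta)>0$, the proposition follows.
\end{proof}

For a trigonometric polynomial $g=\sum_\gamma g_\gamma e^{i\gamma\cdot t}$ and
large $n$, we define the trial polynomial
\begin{equation*}
V_\alpha^g=q_\eta\sum_\gamma g_\gamma Y_{\alpha+\gamma}.
\end{equation*}
By Proposition \ref{bound}, these polynomials are uniformly bounded on $K$ when
$g$ is fixed. The second part of the next result controls them at individual
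points. Its proof passes to a limit of the recurrence relations, in the spirit
of the right limits of Last and Simon \cite{LS}.

\begin{proposition}[Localization]\label{local}
For every $w\in L^1(\sigma)$,
\begin{equation}\label{acpart}
\int_K|V_\alpha^g|^2w\,d\sigma\longrightarrow
\int_{\T^d}|g|^2\,(q_\theta^2w)\circ X_\theta\,dt .
\end{equation}
For every $x\in K$,
\begin{equation}\label{pointwise}
\limsup|V_\alpha^g(x)|^2\le2^dB_\theta^2\sum_{t:\,X_\theta(t)=x}|g(t)|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For continuous $w$, Eq.~\eqref{acpart} follows from Proposition \ref{cheb} and
the uniform convergence $q_\eta\to q_\theta$. Both sides are uniformly bounded
linear functionals of $w\in L^1(\sigma)$. On the left this holds because the
$V_\alpha^g$ are uniformly bounded, and on the right because
$q_\theta^2\nu_\theta'\le1\le\sigma'$. So \eqref{acpart} holds for all $w$.

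Fix $x\in K$, and pass to a subsequence along which $|V_\alpha^g(x)|$ tends to
its upper limit. By Proposition \ref{bound} and a diagonal argument, we may
assume that
\begin{equation*}
U(\gamma)=\lim q_\eta(x)Y_{\alpha+\gamma}(x)
\end{equation*}
exists for all $\gamma\in\mathbb{Z}^d$, with $|U(\gamma)|\le B_\theta$. By
Proposition \ref{triang}, $x_jY_{\alpha+\beta}$ is a combination of the
$Y_{\alpha+\beta+\gamma}$ with $\gamma\in\{-2,\dots,2\}^d$. By Proposition
\ref{cheb}, the coefficient of $Y_{\alpha+\beta+\gamma}$ tends to the Fourier
coefficient $\widehat X_j(\gamma)$ of the $j$th component of $X_\theta$. Hence
\begin{equation*}
x_jU(\beta)=\sum_\gamma\widehat X_j(\gamma)\,U(\beta+\gamma)
\qquad(\beta\in\mathbb{Z}^d,\ 1\le j\le d).
\end{equation*}
Let $\Lambda$ be the distribution on $\T^d$ with
$\Lambda(e^{i\gamma\cdot t})=U(\gamma)$. The last display says that
$(X_j-x_j)\Lambda=0$ for all $j$. So $\Lambda$ is supported in the fibre
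$X_\theta^{-1}(x)$, which has at most $2^d$ points. It follows that
\begin{equation*}
U(\gamma)=\sum_{t\in X_\theta^{-1}(x)}Q_t(\gamma)\,e^{i\gamma\cdot t}
\end{equation*}
with polynomials $Q_t$. Multiplication of $\Lambda$ by a smooth cutoff that
isolates the point $t$ keeps the Fourier coefficients bounded. Hence each $Q_t$
is bounded on $\mathbb{Z}^d$, and is therefore constant. This constant is the
limit of the averages of $U(\gamma)e^{-i\gamma\cdot t}$ over large cubes, so
$|Q_t|\le B_\theta$. Finally,
$\lim V_\alpha^g(x)=\sum_\gamma g_\gamma U(\gamma)=\sum_tQ_t\,g(t)$, and
\eqref{pointwise} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec7}
\subsection{The Upper Bound}
We show that, for every measure $\mu$ and every admissible sequence with limit
$\theta$,
\begin{equation}\label{upper}
\limsup\frac{\cN_\alpha(\mu)}{c(\eta)^{2\alpha+\one}}\le(2\pi)^d\,\cG_\theta(\mu).
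\end{equation}
Let $g\in\mathcal{P}$ and $\alpha'=\alpha-2\cdot\one$. By \eqref{order}, the
leading term of $q_\eta$ is $(-1)^dx^{2\cdot\one}$. The leading term of
$V_{\alpha'}^g$ is thus $(-1)^d\cN_{\alpha'}(\sigma)^{-1/2}x^\alpha$, and
\begin{equation}\label{trial}
\cN_\alpha(\mu)\le\cN_{\alpha'}(\sigma)\int_K|V_{\alpha'}^g|^2d\mu .
\end{equation}

Next we lift the singular part of $\mu$ to the torus. For
$x\in X_\theta(\T^d)$ let $\varphi_j(x)=\arccos(y_j/a_j)$, and define a finite
measure $m_s$ by
\begin{equation*}
\int_{\T^d}f\,dm_s=2^dB_\theta^2\int_{X_\theta(\T^d)}
\sum_\varepsilon f\bigl(\tau_\theta(\varepsilon\varphi(x))\bigr)\,d\mu_s(x).
\end{equation*}
If $\mu_s$ is carried by a Borel set $\Omega$ of Lebesgue measure zero, then
$m_s$ is carried by $X_\theta^{-1}(\Omega)$. This set has Haar measure
$\nu_\theta(\Omega)=0$, so $m_s$ is singular. Put
$w=\mu'/\sigma'\in L^1(\sigma)$ and
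\begin{equation*}
dm=(q_\theta^2w)\circ X_\theta\,dt+dm_s .
\end{equation*}
The measure $m$ is finite and does not depend on $g$. We apply \eqref{acpart} to
the absolutely continuous part of $\mu$. To the singular part we apply
\eqref{pointwise} and Fatou's lemma, which is legitimate because the
$V_{\alpha'}^g$ are uniformly bounded. This gives
\begin{equation*}
\limsup\int_K|V_{\alpha'}^g|^2d\mu\le\int_{\T^d}|g|^2dm .
\end{equation*}
Together with \eqref{trial} and Proposition \ref{cheb}, we obtain
\begin{equation*}
\limsup\frac{\cN_\alpha(\mu)}{c(\eta)^{2\alpha+\one}}\le
(2\pi)^d\,c(\theta)^{-4\cdot\one}\,\cG_\theta(\sigma)\int_{\T^d}|g|^2dm .
\end{equation*}
By \eqref{HL} and \eqref{means}, the infimum of the last integral over
$g\in\mathcal{P}$ is
\begin{equation*}
G\bigl((q_\theta^2w)\circ X_\theta\bigr)
=c(\theta)^{4\cdot\one}\,\cG_\theta(\mu)/\cG_\theta(\sigma).
\end{equation*}
This proves \eqref{upper}.

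\subsection{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}
Let the assumptions of Theorem \ref{thmC} hold. If $\cG_\theta(\mu)=0$, then
\eqref{upper} is all that has to be shown. If $\cG_\theta(\mu)>0$, then
\eqref{upper} and the first part of Proposition \ref{reduction} give
$\cN_\alpha(\mu)/A_{\alpha,\eta}(\mu)\to1$. The same holds for every shifted
sequence $(\alpha+\gamma,\eta)$. The second part of Proposition \ref{reduction}
now completes the proof of Theorem \ref{thmC}.

The choice $\eta=\theta$ yields \eqref{normasym} and Theorem \ref{thmB}. The
inequality in Theorem \ref{thmA} is trivial if $\cG_\theta(\mu)=0$, and is
otherwise contained in Proposition \ref{biorth}.

\subsection{Proof of Corollary \ref{corU}}
Let $p'<2$ be the exponent conjugate to $p$. The function
$(a^2-y^2)^{-1/2}$, extended by zero outside $(-a,a)$, depends continuously on
$a\in(0,1]$ in $L^{p'}(-1,1)$. On $Z_\theta$ the $r_j$ are bounded below,
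locally uniformly in $\theta$. Hence $\theta\mapsto\nu_\theta'$ is continuous
into $L^{p'}(K)$. By H\"older's inequality, $\theta\mapsto\cG_\theta(\mu)$ is
continuous and positive. Every sequence of multi-indices as in the corollary has
a subsequence along which $(\alpha,\alpha/n)$ is admissible, and Theorem
\ref{thmC} applies to that subsequence.

\subsection{Proof of Corollary \ref{corG}}
A uniformly distributed $\theta\in\Sigma$ is proportional to a vector of
independent standard exponential random variables. The $b_j$ with $\ell_j>0$ are
therefore independent, with densities $\ell_jb^{\ell_j-1}$ on $(0,1)$. For
$\ell\ge1$, a change of scale gives
\begin{equation*}
\int_0^{\sqrt{1-y^2}}\frac{\ell\,b^{\ell-1}\,db}{\pi\sqrt{1-b^2-y^2}}
=\mathrm{const}\cdot(1-y^2)^{(\ell-1)/2}.
\end{equation*}
For $\ell_j=0$, the $j$th factor in \eqref{nu} is already proportional to the
$j$th factor in \eqref{sigma}. Thus $\int_\Sigma\nu_\theta\,d\theta=\omega$. The
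positive part of $\log\mu'$ is $\omega$-integrable, since it belongs to
$L^3(K)$ while $\sigma'\in L^{3/2}(K)$. The corollary now follows from Fubini's
theorem.

\begin{thebibliography}{99}

\bibitem{ABL} G. Alpan, T. Bayraktar, and N. Levenberg, \emph{Widom factors in
$\mathbb{C}^n$}, arXiv:2504.17727.

\bibitem{Blo} T. Bloom, \emph{Orthogonal polynomials in $\mathbb{C}^n$}, Indiana
Univ. Math. J. \textbf{46} (1997), 427--452.

\bibitem{BBL} T. Bloom, L. Bos, and N. Levenberg, \emph{The transfinite diameter
of the real ball and simplex}, Ann. Polon. Math. \textbf{106} (2012), 83--96.

\bibitem{DGIX} A. M. Delgado, J. S. Geronimo, P. Iliev, and Y. Xu, \emph{On a two
variable class of Bernstein--Szeg\H{o} measures}, Constr. Approx. \textbf{30}
(2009), 71--91.

\bibitem{DY} S. A. Denisov and M. L. Yattselev, \emph{Asymptotics of polynomials
orthogonal on an interval with varying weights}, arXiv:2608.05236.

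\bibitem{vD1} J. F. van Diejen, \emph{Asymptotic analysis of (partially)
orthogonal polynomials associated with root systems}, Int. Math. Res. Not.
(2003), 387--410.

\bibitem{vD2} J. F. van Diejen, \emph{Asymptotics of multivariate orthogonal
polynomials with hyperoctahedral symmetry}, arXiv:math/0412532.

\bibitem{DX} C. F. Dunkl and Y. Xu, \emph{Orthogonal Polynomials of Several
Variables}, 2nd ed., Cambridge University Press, 2014.

\bibitem{HL} H. Helson and D. Lowdenslager, \emph{Prediction theory and Fourier
series in several variables}, Acta Math. \textbf{99} (1958), 165--202.

\bibitem{KL} A. Kro\'o and D. S. Lubinsky, \emph{Christoffel functions and
universality in the bulk for multivariate orthogonal polynomials}, Canad. J.
Math. \textbf{65} (2013), 600--620.

\bibitem{LS} Y. Last and B. Simon, \emph{Eigenfunctions, transfer matrices, and
absolutely continuous spectrum of one-dimensional Schr\"odinger operators},
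Invent. Math. \textbf{135} (1999), 329--367.

\bibitem{Lyo} R. Lyons, \emph{Szeg\H{o} limit theorems}, Geom. Funct. Anal.
\textbf{13} (2003), 574--590.

\bibitem{Rud} W. Rudin, \emph{Fourier Analysis on Groups}, Interscience, New
York, 1962.

\bibitem{Rui} S. N. M. Ruijsenaars, \emph{Factorized weight functions vs.\
factorized scattering}, Comm. Math. Phys. \textbf{228} (2002), 467--494.

\bibitem{Sim} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle}, Parts 1
and 2, American Mathematical Society, 2005.

\bibitem{Sze} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American
Mathematical Society, 1975.

\bibitem{Tot} V. Totik, \emph{Weighted Approximation with Varying Weight},
Lecture Notes in Math. 1569, Springer, 1994.

\bibitem{Xu1} Y. Xu, \emph{Asymptotics for orthogonal polynomials and Christoffel
functions on a ball}, Methods Appl. Anal. \textbf{3} (1996), 257--272.

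\bibitem{Xu2} Y. Xu, \emph{Analysis on the unit ball and on the simplex},
Electron. Trans. Numer. Anal. \textbf{25} (2006), 284--301.

\bibitem{Zah} V. P. Zaharjuta, \emph{Transfinite diameter, \v{C}eby\v{s}ev
constants, and capacity for compacta in $\mathbb{C}^n$}, Math. USSR-Sb.
\textbf{25} (1975), 350--364.

\end{thebibliography}

\end{document}
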